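\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dia}[1]{\langle #1\rangle}

\begin{document}

\title{Torsion points of prime order on elliptic curves\\ and denominators of $j$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
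\maketitle

\begin{abstract}
We prove that if an elliptic curve over a number field of degree $d$ has a
rational point of prime order $p$, then
$p\ll_{\varepsilon}(d+(d^2h)^{1/3})^{1+\varepsilon}$, where $h$ is the
non-archimedean part of the height of its $j$-invariant.
The bound of Masser and David grows like $d$ times the full height.
The proof rests on congruences of Wieferich type between the primes of bad
reduction, which we obtain by integrating products of Eisenstein series of
weight one $\ell$-adically.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro}

The order of a torsion point on an elliptic curve over a number field is
expected to grow at most almost linearly with the degree of the field.
The published uniform bounds are exponential in the degree, and the published
polynomial bounds involve an invariant of the curve, such as its height.
Here we reduce the dependence on the height to a cube root for points of prime
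order.

Let $K$ be a number field of degree $d$, and let $E$ be an elliptic curve over
$K$ with invariant $j$. Let $h(j)$ be the absolute logarithmic height of $j$,
and let
$$h_0(j):=\frac1d\sum_{v\nmid\infty}\max\{0,-\ord_v(j)\}\log\N v\ \leq\ h(j)$$
be the contribution of its denominator.
Suppose that $E(K)$ contains a point $P$ of prime order $p$.
The following bounds are known.

\begin{thm}
\label{known}
(1) {\rm (Merel \cite{Me}, Oesterl\'e \cite[Appendix A]{DKSS})}
We have $p\leq(3^{d/2}+1)^2$.

(2) {\rm (Hindry and Silverman \cite{HS2})}
If $h_0(j)=0$, then $p\ll d\log 2d$.

(3) {\rm (Masser \cite{Mas}, David \cite{Da})}
We have $p\ll d\,(h(j)+\log 2d)$.
\end{thm}

Curves with complex multiplication give infinitely many examples with
$p\gg d$. One hopes that $p\ll_{\varepsilon}d^{1+\varepsilon}$ holds for every
curve. See \cite{HS2} and \cite{CP} for this question, and \cite{Pe} for a
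bound in terms of the Szpiro ratio. We prove the following.

\begin{thm}
\label{main}
For every $\varepsilon>0$ there is an effective constant $C(\varepsilon)$,
depending only on $\varepsilon$, such that
$$p\leq C(\varepsilon)\left(d+\bigl(d^2h_0(j)\bigr)^{1/3}\right)^{1+\varepsilon}.$$
\end{thm}

For example, if $h(j)\leq d^A$ with $A\geq 1$, then Theorem \ref{known} (3)
gives the exponent $A+1$ for $d$, while Theorem \ref{main} gives
$(A+2)/3+\varepsilon$.

The main step holds with no restriction on the height.
To state it, assume $p\geq 5$ and put $G:=\F_p^{\times}/\{\pm1\}$.

\begin{defn}
\label{defN}
Let $v$ be a finite place of $K$ with $\ord_v(j)<0$.
Over an extension of $K_v$ of degree at most $2$, the pair $(E,P)$ is isomorphic
to $(\mathbb{G}_m/q^{\Z},z)$, where $q\in K_v$ and $z^p=q^m$ for some $m\in\Z$.
The class $c_v$ of $m$ in $\F_p/\{\pm1\}$ is called the type of $(E,P)$ at $v$.
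For $c\in G$, put
$$N_c:=\prod_{v\,:\,c_v=c}(\N v)^{-\ord_v(j)/p}.$$
\end{defn}

The $N_c$ are positive integers (Lemma \ref{basic}).

\begin{thm}
\label{cong}
Let $\ell\ne p$ be an odd prime number, and let $\kappa\geq1$ be an integer.
Then
$$N_c^{\ell-1}\equiv N_{\ell c}^{\ell-1}\bmod{\ell^{\kappa}}$$
holds for all $c\in G$ with at most
$9\kappa\ell d+2\kappa^{-1}p\log p$ exceptions.
\end{thm}

\begin{rmk}
We do not prove the uniform bound $p\ll_{\varepsilon}d^{1+\varepsilon}$.
The height enters Theorem \ref{main} at just one point, where we pass from a
congruence in Theorem \ref{cong} to an equality.
\end{rmk}

As in the work of Mazur \cite{Maz}, Kamienny \cite{Kam} and Merel \cite{Me}, we
use a quotient of rank zero of a modular Jacobian. We also use the operator
$T_{\ell}-1-\ell\dia{\ell}$, which is familiar as an annihilator of rational
torsion (cf.\ \cite{DKSS}). We do not use a formal immersion.
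By a theorem of Borisov and Gunnells \cite{BG}, the differentials of the
quotient come from products of two Eisenstein series, so their integrals can be
arranged in a square matrix. We compute this matrix globally, and we show by a
local argument that it is $\ell$-adically close to a matrix of small rank.

Section \ref{prelim} collects facts on cusps and local heights.
Section \ref{distr} shows that many of the $N_c$ exceed $1$, and
Section \ref{units} expresses values of modular units through the $N_c$.
The two descriptions of the matrix are given in Sections \ref{intI} and
\ref{intII}, and they yield Theorem \ref{cong}.
Theorem \ref{main} is deduced in Section \ref{apply}.

\vspace{5mm}
\noindent
{\bf Notation}

\vspace{1mm}
From now on $p\geq5$ and $n:=(p-1)/2$. We regard $\Qb$ as a subfield of $\C$,
and put $\e(x):=e^{2\pi ix}$ and $\zeta:=\e(1/p)$.
Let $B_1$ and $B_2$ be the functions of period $1$ which equal $x-\frac12$ and
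$x^2-x+\frac16$ on $[0,1)$.
Let $B_{1,\chi}$ and $B_{2,\chi}$ be the generalized Bernoulli numbers of a
non-trivial character $\chi$ modulo $p$. Recall that $B_{1,\chi}\ne0$ for odd
$\chi$, and $B_{2,\chi}\ne0$ for even $\chi$.
We write $\Tate(q)$ for the Tate curve $\mathbb{G}_m/q^{\Z}$, and $\N v$ for the
order of the residue field at $v$.
Implied constants are absolute unless a subscript shows otherwise.

\section{Cusps and local heights}
\label{prelim}

Let $Y$ be the moduli scheme over $\Z[1/p]$ of elliptic curves with a point of
order $p$, and let $X=X_1(p)$ be its compactification.
It is smooth and proper, and its fibers are geometrically connected
(\cite{DR}). For $c\in G$, put
$$x_c(q):=(\Tate(q^p),q^c),\qquad y_c(q):=(\Tate(q),\zeta^c).$$
At $q=0$ these families give the $2n$ cusps of $X$, which we denote by $0_c$ and
$\infty_c$. In each case $q$ is a local parameter.
The families $x_c(q)$ and the cusps $0_c$ are defined over $\Q$.

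For a prime number $\ell\ne p$, put $\dia{\ell}(E,P):=(E,\ell P)$ and
$T_{\ell}(E,P):=\sum_C(E/C,P\bmod C)$, where $C$ runs through the subgroups of
order $\ell$. Then
\begin{equation}
\label{heckecusp}
\begin{aligned}
T_{\ell}\,x_c(q)&=x_c(q^{\ell})+\sum_{q_1^{\ell}=q}x_{\ell c}(q_1),
&\dia{\ell}\,x_c(q)&=x_{\ell c}(q),\\
T_{\ell}\,y_c(q)&=y_{\ell c}(q^{\ell})+\sum_{q_1^{\ell}=q}y_c(q_1),
&\dia{\ell}\,y_c(q)&=y_{\ell c}(q).
\end{aligned}
\end{equation}

\begin{lem}
\label{basic}
(1) Each $N_c$ is a positive integer, and
$\sum_{c\in G}\log N_c\leq d\,h_0(j)/p$.

(2) A prime number divides $N_c$ for at most $d$ elements $c\in G$.
\end{lem}

\begin{proof}
Suppose $c_v\ne0$. Taking valuations in $z^p=q^m$, we see that $p$ divides
$2m\,\ord_v(q)=-2m\,\ord_v(j)$. Hence $p$ divides $\ord_v(j)$, and $N_c$ is an
integer. The inequality is clear from the definitions.
For (2), there are at most $d$ places above a given prime number, and each of
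them contributes to at most one $N_c$.
\end{proof}

Let $L$ be a field of characteristic $0$, complete with respect to a discrete
valuation $w$. For an elliptic curve over $L$, let $\lambda_w$ be its N\'eron
local height function, normalized as in \cite[Chapter VI]{Si}.
It is independent of the Weierstrass equation and invariant under finite
extensions of $L$. If $\psi_a$ is the $a$-th division polynomial and $\Delta$ is
the discriminant, then
\begin{equation}
\label{division}
\lambda_w(aQ)=a^2\lambda_w(Q)+w(\psi_a(Q))-\frac{a^2-1}{12}\,w(\Delta)
\end{equation}
for any point $Q$ with $aQ\ne0$ (\cite[Exercise 6.4]{Si}).
The type of a point of $Y(L)$ with $w(j)<0$ is defined as in
Definition \ref{defN}.

\begin{lem}
\label{local}
Let $(E',Q)\in Y(L)$ have invariant $j'$. Then there is a number $\mu\geq0$ such
that, for all $a\in\F_p^{\times}$,
$$\lambda_w(aQ)=
\begin{cases}
\mu&\text{if $w(j')\geq0$},\\
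\mu-\frac12B_2(ac/p)\,w(j')&\text{if $w(j')<0$ and the type is $c$}.
\end{cases}$$
\end{lem}

\begin{proof}
After extending $L$, we may assume that $E'$ has good reduction or is a Tate
curve. In the first case $\lambda_w=\frac12\max\{0,-w(x)\}$, where $x$ is the
first coordinate on a smooth Weierstrass model (\cite[Theorem VI.4.1]{Si}).
For $r>0$, the origin and the points with $\lambda_w\geq r$ form a subgroup.
So $\lambda_w$ takes the same value at all generators of $\dia{Q}$.
In the second case we apply \cite[Theorem VI.4.2]{Si}. It gives $\mu=0$ if
$c\ne0$, and $\mu=w(1-\zeta)$ if $c=0$.
\end{proof}

\section{Distribution of the types}
\label{distr}

In this section we use the averaging method of Hindry and Silverman
(\cite{HS1}, \cite{HS2}, cf.\ \cite{Pe}), together with Elkies' smoothing of the
archimedean local height (\cite[Chapter VI, \S5]{La}).

\begin{prop}
\label{many}
Assume $p\geq80\,d\log(200d)$. Then $N_c>1$ for at least $p/60$ elements
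$c\in G$.
\end{prop}

\begin{proof}
Put $t:=1/(100d)$.

Let $\sigma:K\hookrightarrow\C$ be an embedding.
Write $\sigma E(\C)=\C/(\Z+\tau\Z)$ with $y:=\mathrm{Im}\,\tau\geq\sqrt3/2$.
For $(\mu,\nu)\in\Z^2$, put $Q_{\mu,\nu}:=2\pi|\mu\tau+\nu|^2/y$.
The N\'eron function $\lambda_{\sigma}(r+s\tau)$ has the Fourier series
$\sum_{(\mu,\nu)\ne0}Q_{\mu,\nu}^{-1}\,\e(\nu s-\mu r)$. Put
$$\lambda_{\sigma,t}(r+s\tau):=
\sum_{(\mu,\nu)\ne0}\frac{e^{-tQ_{\mu,\nu}}}{Q_{\mu,\nu}}\,\e(\nu s-\mu r).$$
The derivative of this series in $t$ is $1$ minus the heat kernel, so it is at
most $1$. Hence $\lambda_{\sigma,t}\leq\lambda_{\sigma}+t$ away from the origin.

Let $b_{\sigma}=(y/2\pi)e^{-2\pi t/y}$ be the coefficient with
$(\mu,\nu)=(0,1)$. Then $b_{\sigma}\geq1/8$, and the coefficients with $\mu=0$
have sum at most $(\pi^2/3)b_{\sigma}\leq4b_{\sigma}$. For $\mu\ne0$ we have
$Q_{\mu,\nu}\geq|\mu|$ and
$$\sum_{\nu}Q_{\mu,\nu}^{-1}\leq
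\frac{y}{2\pi}\left(\frac1{\mu^2y^2}+\frac{\pi}{|\mu|y}\right)\leq\frac1{|\mu|}.$$
So the coefficients with $\mu\ne0$ have sum at most
$-2\log(1-e^{-t})\leq2\log(200d)$.

Let $v$ be a finite place with $\ord_v(j)<0$. Lift $c_v$ to $\F_p$, and put
$b_v:=-\ord_v(j)\log\N v/(4\pi^2)$. Then
$$\beta_v(a):=-\tfrac12B_2(ac_v/p)\,\ord_v(j)\log\N v
=b_v\sum_{\nu\ne0}\nu^{-2}\,\e(\nu ac_v/p),$$
and these coefficients have sum at most $4b_v$.

Define a real function on $\F_p$ by
$$\varphi(a):=\sum_{\sigma}\lambda_{\sigma,t}(a\,\sigma P)+\sum_v\beta_v(a).$$
For $a\ne0$, the local heights of the torsion point $aP$ add up to zero
(\cite[Theorem VI.2.1]{Si}). So Lemma \ref{local} gives
$\varphi(a)\leq dt=1/100$ for $a\ne0$.
The above expansions show
$$\varphi(a)=\sum_{c\in\F_p}R(c)\,\e(ac/p)\qquad\text{with }R(c)\geq0.$$
Let $i$ run through all the indices $\sigma$ and $v$. Put $c_{\sigma}:=ps\bmod p$
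if $\sigma P=r+s\tau$. With $S:=\varphi(0)$, we have
\begin{equation}
\label{mass}
R(c)\geq\sum_{c_i=c}b_i,\qquad S\leq4\sum_ib_i+2d\log(200d).
\end{equation}
On the other hand,
$$R(c)\leq R(0)+R(c)=\frac1p\sum_{a\in\F_p}\varphi(a)\bigl(1+\cos(2\pi ac/p)\bigr)
\leq\frac{2S}p+\frac1{50}.$$
Taking $c=c_{\sigma}$ and using $b_{\sigma}\geq1/8$, we get $S\geq p/20$.
Therefore $R(c)\leq3S/p$ for all $c$.
The assumption on $p$ gives $2d\log(200d)\leq S/2$, and so $\sum_ib_i\geq S/8$
by (\ref{mass}). Hence the $c_i$ take at least $p/24$ values in $\F_p$.
We discard $0$ and the $c_{\sigma}$, which account for at most $d+1\leq p/200$
values. The remaining ones give at least $p/60$ elements of $G$.
\end{proof}

\begin{rmk}
Proposition \ref{many} and Lemma \ref{basic} (1) already give
$p\ll d\log2d+(d\,h_0(j))^{1/2}$. The rest of this article shows that many of
the $\log N_c$ are almost as large as $p/d$, and this replaces the square root
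by a cube root.
\end{rmk}

\section{Values of modular units}
\label{units}

A modular unit is an invertible function on $Y\otimes\Qb$.

\begin{lem}
\label{norm}
Let $U$ be a modular unit with divisor $\sum_{c\in G}m_c\,0_c$.
Assume that the series $U(x_1(q))$ has leading coefficient $1$.
Then $U$ is defined over $\Q$, and
$$\Norm_{K/\Q}\,U(E,P)=\pm\prod_{c\in G}N_c^{m_c}.$$
\end{lem}

\begin{proof}
Since the divisor of $U$ is rational, $U$ is a constant multiple of a function
over $\Q$. The constant is rational because of the leading coefficient.

Consider the linear map sending a function $e:G\to\Q$ to the function
$c\mapsto\frac p2\sum_{a\in G}e_aB_2(ac/p)$. It is bijective on the functions of
sum zero, since $B_{2,\chi}\ne0$ for even $\chi\ne1$.
Let $e_1,\ldots,e_n$ be the values of the preimage of $(m_c)$.
We add a rational number $\xi$ to $e_1$ and put $e_{p+1}:=-\xi$, with $\xi$
chosen so that $\sum e_aa^2=0$. After multiplying by a common denominator $k$,
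we have integers $e_a$ such that
$$\sum_ae_a=\sum_ae_aa^2=0,\qquad
\frac p2\sum_ae_aB_2(ac/p)=km_c\quad(c\in G).$$
As $\psi_a$ has weight $a^2-1$, the product $F(E',Q):=\prod_a\psi_a(Q)^{e_a}$ is
a modular unit over $\Q$. Let $L$ and $w$ be as in Section \ref{prelim}, and let
$x\in Y(L)$. By (\ref{division}) and Lemma \ref{local}, we have
\begin{equation}
\label{valF}
w(F(x))=
\begin{cases}
-km_c\,w(j(x))/p&\text{if $w(j(x))<0$ and the type is $c\ne0$},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
Applying this to $x_c(q)$ and $y_c(q)$ over $\Qb((q))$, we find that $F$ and
$U^k$ have the same divisor. So $F=\gamma U^k$ with $\gamma\in\Q^{\times}$.

Let $r$ be any prime number. Apply (\ref{valF}) to $x=x_1(r^i)\in Y(\Q_r)$ with
$i$ large. Both $F(x)$ and $U(x)^k$ have valuation $km_1i$, and so $\gamma$ is a
unit at $r$. Hence $\gamma=\pm1$.
The lemma now follows from (\ref{valF}) for $(E,P)$ at all finite places of $K$.
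\end{proof}

Until the end of Section \ref{intII}, fix an odd prime number $\ell\ne p$. Put
$$\eta:=T_{\ell}-1-\ell\dia{\ell},\qquad
Z:=\sum_{\sigma:K\hookrightarrow\Qb}(\sigma E,\sigma P),\qquad D:=\eta Z.$$
Then $D$ is a $\Q$-rational divisor of degree zero, supported on $Y$.
We extend functions to divisors multiplicatively. For $c\in G$, put
$$M_c:=(N_c/N_{c/\ell})^{\ell-1}.$$

\begin{prop}
\label{unitD}
Let $u$ be any modular unit, and let $m_c$ be its order at $0_c$. Then
$u(D)=\pm\prod_{c\in G}M_c^{m_c}$.
\end{prop}

\begin{proof}
The function $U(x):=u(\eta x)$ is a modular unit. We compute it at the cusps by
(\ref{heckecusp}). Let $m'_c$ be the order of $u$ at $\infty_c$. Then the order
of $U$ at $\infty_c$ is $\ell m'_{\ell c}+m'_c-m'_c-\ell m'_{\ell c}=0$.
Write $u(x_c(q))=\gamma_cq^{m_c}+\cdots$. The product of the $\ell$-th roots of
$q$ is $q$, because $\ell$ is odd. So the leading term of $U(x_c(q))$ is
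$$\frac{\gamma_cq^{\ell m_c}\cdot\gamma_{\ell c}^{\ell}q^{m_{\ell c}}}
{\gamma_cq^{m_c}\cdot\gamma_{\ell c}^{\ell}q^{\ell m_{\ell c}}}
=q^{(\ell-1)(m_c-m_{\ell c})}.$$
Therefore Lemma \ref{norm} applies to $U$, and we get
$$u(D)=U(Z)=\pm\prod_cN_c^{(\ell-1)(m_c-m_{\ell c})}=\pm\prod_cM_c^{m_c}.\qedhere$$
\end{proof}

\section{Integrals of products of Eisenstein series (I)}
\label{intI}

Fix an embedding $\Qb\hookrightarrow\C_{\ell}$. Let $W\subseteq\C_{\ell}$ be the
ring of Witt vectors of $\overline{\F}_{\ell}$. Normalize the valuation and the
logarithm by $\ord_{\ell}(\ell)=1$ and $\log_{\ell}(\ell)=0$.
On each residue disc of $X(\C_{\ell})$, choose a parameter $t$ which identifies
the completed local ring of $X\otimes W$ with $W[[t]]$.
If the disc contains a cusp, we take $t=q$.

\begin{lem}
\label{ES}
The divisor $D$ has degree zero on every residue disc.
\end{lem}

\begin{proof}
Let $\Phi$ be the Frobenius map on $X(\overline{\F}_{\ell})$.
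If $x$ reduces to $\overline x$, then $T_{\ell}x$ reduces to
$\Phi\overline x+\ell\dia{\ell}\Phi^{-1}\overline x$ by the Eichler--Shimura
relation (cf.\ \cite[\S8.5]{DI}).
The reduction of $Z$ is fixed by $\Phi$, since $Z$ is $\Q$-rational.
So $T_{\ell}Z$ and $Z+\ell\dia{\ell}Z$ have the same reduction.
\end{proof}

Let $\alpha$ be a differential on $X\otimes\C_{\ell}$ which is regular on $Y$
and has at most simple poles at the cusps. On a residue disc we have
$\alpha=\sum_{m\geq0}a_mt^{m-1}dt$, with the primitive
$a_0\log_{\ell}t+\sum_{m\geq1}a_mt^m/m$.
We evaluate this primitive on the part of $D$ in the disc, and add over all
discs. Call the result $I(\alpha)$. By Lemma \ref{ES}, constants of integration
do not affect $I(\alpha)$. The linear form $I$ has the following two properties.

(i) If $\alpha$ is holomorphic, then $I(\alpha)$ is the $\ell$-adic abelian
integral of $\alpha$ over the class of $D$ in the Jacobian $J$ of $X$
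(\cite{Co}). In particular, $I(\alpha)=0$ if $\alpha$ comes from a quotient of
$J$ over $\Q$ with finitely many rational points.

(ii) If $u$ is a modular unit, then $I(du/u)=\log_{\ell}u(D)$.
Indeed, on each disc we have $u=\gamma t^m(1+g(t))$ with $|g(t)|<1$, and so
$\log_{\ell}u$ differs from the above primitive by a constant.

Let $\omega$ be the Hodge bundle on $X$. The Kodaira--Spencer isomorphism
identifies $\omega^{\otimes2}$ with $\Omega^1_X(\text{cusps})$ over $\Z[1/p]$.
On $\Tate(q)$, it sends the square of the canonical differential to $dq/q$
(\cite[\S1.5]{Katz}).

For $a\in\F_p^{\times}$, let $s_a$ be Hecke's Eisenstein series of weight one
attached to the point $aQ$ of a pair $(E',Q)$. If $E'=\C/(\Z+\tau\Z)$ and
$aQ=z=r+s\tau$ with $0\leq s<1$, its value with respect to $2\pi i\,dz$ is
$$s+\frac{\e(z)+1}{2(\e(z)-1)}-\sum_{\mu,\nu\geq1}\e(\mu\nu\tau)\bigl(\e(\nu z)-\e(-\nu z)\bigr).$$
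This is the form $s_{a/p}$ of \cite[\S3]{BG}.
Its expansion at $\infty_1$ has coefficients in $\Z[\zeta,1/2p]$.
So $s_a\in H^0(X\otimes W,\omega)$ by the $q$-expansion principle
(\cite[\S1.6]{Katz}). The constant term of $s_a(x_c(q))$ is $B_1(ac/p)$.
Hence the differential $s_as_b$ satisfies
\begin{equation}
\label{residue}
\Res_{0_c}(s_as_b)=p\,B_1(ac/p)\,B_1(bc/p).
\end{equation}

Let $S_0$ be the span of the newforms $f$ of weight two on $\Gamma_1(p)$ with
$L(f,1)\ne0$.

\begin{thm}
\label{BGK}
(1) {\rm (Borisov and Gunnells \cite[\S4]{BG})}
Each product $s_as_b$ is the sum of an element of $S_0$ and an Eisenstein series
of weight two.

(2) {\rm (Shimura \cite[Theorem 1]{Sh}, Kato \cite[Corollary 14.3]{Kato})}
The space $S_0$ is the space of differentials of a quotient $A$ of $J$ over
$\Q$, and $A(\Q)$ is finite.
\end{thm}

\begin{prop}
\label{formula}
For all $a,b\in\F_p^{\times}$, we have
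$$I(s_as_b)=p\sum_{c=1}^nB_1(ac/p)\,B_1(bc/p)\log_{\ell}M_c.$$
\end{prop}

\begin{proof}
Consider the equality
\begin{equation}
\label{resformula}
I(\alpha)=\sum_{c\in G}\Res_{0_c}(\alpha)\log_{\ell}M_c.
\end{equation}
It holds for $\alpha=du/u$ by (ii) and Proposition \ref{unitD}.
It holds for each $\alpha\in S_0$ defined over $\Qb$, since both sides vanish by
(i) and Theorem \ref{BGK} (2).
The Eisenstein series of weight two are spanned by the differentials $du/u$.
So, by Theorem \ref{BGK} (1), the form $s_as_b$ is a $\Qb$-linear combination of
differentials of these two kinds. Hence (\ref{resformula}) holds for $s_as_b$,
and we conclude by (\ref{residue}).
\end{proof}

\section{Integrals of products of Eisenstein series (II)}
\label{intII}

Put $H:=(I(s_as_b))_{1\leq a,b\leq n}$. On each residue disc, the pairing
$(f,g)\mapsto I(fg)$ is given by a Hankel matrix whose entries decay
geometrically. Such decay is also what drives the Borel--Dwork rationality
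criterion \cite{Dw}. In our setting it gives the following.

\begin{lem}
\label{rank}
For every integer $k\geq1$, we can write $H=H_1+\ell^kH_2$, where
$H_2\in\M_n(W)$ and $H_1$ has rank at most $2k(\ell+1)d$.
\end{lem}

\begin{proof}
Put $D^+:=T_{\ell}Z$ and $D^-:=Z+\ell\dia{\ell}Z$. These are effective
$\Q$-rational divisors of degree $(\ell+1)d$.
Take a residue disc which meets them. By Lemma \ref{ES}, they have the same
degree $e\geq1$ on this disc. Their points there are the roots of monic
polynomials $F^{\pm}\in W[t]$ with $F^{\pm}\equiv t^e\bmod\ell$.
Write $F^{\pm}(t)=t^e(1+\ell g^{\pm}(1/t))$, where $g^{\pm}\in TW[T]$ has degree
at most $e$. Let $p_m^{\pm}$ be the sum of the $m$-th powers of the roots of
$F^{\pm}$. Then
$$\sum_{m\geq1}\frac{p_m^{\pm}}mT^m=-\log(1+\ell g^{\pm}(T))
=\sum_{i\geq1}\frac{(-\ell)^i}{i}\,g^{\pm}(T)^i.$$
Only the terms with $i\geq m/e$ contribute to $T^m$, and
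$\ord_{\ell}(\ell^i/i)\geq i/2$. Hence
\begin{equation}
\label{decay}
\ord_{\ell}(p_m^{\pm}/m)\geq m/(2e).
\end{equation}

Trivialize $\omega$ over $W[[t]]$. Let $f,g\in H^0(X\otimes W,\omega)$, and
suppose that the first $2ek$ Taylor coefficients of $f$ vanish.
Then $fg=\sum_{m\geq2ek}a_mt^{m-1}dt$ with $a_m\in W$, whether or not the disc
contains a cusp. The disc contributes $\sum_ma_m(p_m^+-p_m^-)/m$ to $I(fg)$, and
this lies in $\ell^kW$ by (\ref{decay}).

Let $V\subseteq W^n$ consist of the vectors $(\xi_a)$ for which
$f=\sum_a\xi_as_a$ satisfies this vanishing condition on every disc meeting
$D^{\pm}$. The degrees $e$ add up to $(\ell+1)d$. So $V$ is the kernel of a
linear map $W^n\to W^{2k(\ell+1)d}$, and it is a direct summand of $W^n$.
We have shown $HV\subseteq\ell^kW^n$. Let $\pi\in\M_n(W)$ be a projector onto
$V$. Then $H_1:=H(1-\pi)$ and $H_2:=\ell^{-k}H\pi$ have the required properties.
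\end{proof}

Put $B:=(B_1(ac/p))_{1\leq a,c\leq n}\in\M_n(W)$. This matrix is symmetric, and
its determinant is essentially Maillet's determinant (cf.\ \cite{CO}).
It need not be a unit in $W$, so we need the following.

\begin{lem}
\label{maillet}
We have $\det B\ne0$. For every integer $\kappa\geq1$, we can write
$\ell^{\kappa}B^{-1}=C_1+C_2$, where $C_2\in\M_n(W)$ and $C_1$ has rank at most
$\kappa^{-1}p\log p$.
\end{lem}

\begin{proof}
The vectors $(\chi(c))_{1\leq c\leq n}$ with $\chi$ odd form a basis of $\C^n$,
and $B$ sends $(\chi(c))$ to $\frac12B_{1,\chi}(\overline{\chi}(a))$.
So $\det B\ne0$. The entries of $2pB$ are integers of absolute value less than
$p$. By Hadamard's inequality $|\det(2pB)|\leq p^{3n/2}$, and hence
$\ord_{\ell}(\det B)\leq p\log p$.
Therefore at most $\kappa^{-1}p\log p$ elementary divisors of $B$ over $W$ have
valuation greater than $\kappa$. We obtain $C_1$ from these elementary divisors
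in the Smith normal form, and $C_2$ from the others.
\end{proof}

\noindent
(Proof of Theorem \ref{cong})

Let $\Lambda$ be the diagonal matrix with entries $\log_{\ell}M_c$ for
$1\leq c\leq n$. Proposition \ref{formula} says $H=pB\Lambda B$.
We apply Lemma \ref{maillet}, and Lemma \ref{rank} with $k=3\kappa$. This gives
\begin{align*}
p\,\ell^{2\kappa}\Lambda&=(C_1+C_2)H(C_1+C_2)\\
&=C_1H(C_1+C_2)+C_2HC_1+C_2H_1C_2+\ell^{3\kappa}C_2H_2C_2.
\end{align*}
So the matrix $\Lambda':=\Lambda-p^{-1}\ell^{\kappa}C_2H_2C_2$ has rank at most
$$\rho:=6\kappa(\ell+1)d+2\kappa^{-1}p\log p.$$
Let $\Sigma$ be the set of $c$ with $\ord_{\ell}(\log_{\ell}M_c)<\kappa$.
In the principal submatrix of $\Lambda'$ indexed by $\Sigma$, divide the row $c$
by $\log_{\ell}M_c$. The result is congruent to the identity matrix modulo
$\ell$, so it is invertible. Hence $\sharp\Sigma\leq\rho$.

By Lemma \ref{basic} (2), there are at most $2d$ elements $c$ such that $\ell$
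divides $N_cN_{c/\ell}$. For any other $c$ we have $M_c\in1+\ell\Z_{\ell}$, and
then $\ord_{\ell}(\log_{\ell}M_c)=\ord_{\ell}(M_c-1)$.
If moreover $c\not\in\Sigma$, we get
$N_c^{\ell-1}\equiv N_{c/\ell}^{\ell-1}\bmod{\ell^{\kappa}}$.
Since $6\kappa(\ell+1)d+2d\leq9\kappa\ell d$, the theorem follows on replacing
$c$ by $\ell c$.
\qed

\section{Application to the order of a torsion point}
\label{apply}

Fix an integer $k\geq3$. In this section, ``$p$ is large'' means that $p$
exceeds an effective constant depending only on $k$. Put
$$\delta:=\frac1{480k},\qquad L:=(p/2)^{1/k}.$$

\begin{lem}
\label{move}
Assume that $p$ is large and $d\leq p^{1-2/k}$. Then there is an odd prime
number $\ell\leq L$ such that $N_c\ne N_{\ell c}$ for at least $4\delta p$
elements $c\in G$.
\end{lem}

\begin{proof}
Let $\cP$ be the set of odd prime numbers up to $L$.
By Chebyshev's estimate $(\sharp\cP)^k\gg_kp/(\log p)^k$, and so
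$(\sharp\cP)^k\geq2\,k!\,d$.
A product $\ell_1\cdots\ell_k$ of elements of $\cP$ is less than $p/2$.
Hence each element of $G$ is the class of such a product for at most $k!$ tuples
$(\ell_1,\ldots,\ell_k)$.

Suppose $N_c>1$. By Lemma \ref{basic} (2), we have $N_{c'}=N_c$ for at most $d$
elements $c'$. So $N_{\ell_1\cdots\ell_kc}\ne N_c$ for at least half of the
tuples in $\cP^k$. By Proposition \ref{many}, this inequality holds for at least
$(p/120)(\sharp\cP)^k$ elements $(c,\ell_1,\ldots,\ell_k)$ of $G\times\cP^k$.
For each of them there is an index $i$ such that $N_{\ell_ic'}\ne N_{c'}$, where
$c'=\ell_1\cdots\ell_{i-1}c$. Therefore
$$k\,(\sharp\cP)^{k-1}\sum_{\ell\in\cP}\sharp\{c\in G\mid N_c\ne N_{\ell c}\}
\geq\frac p{120}(\sharp\cP)^k.$$
So some term of the sum is at least $p/(120k)=4\delta p$.
\end{proof}

\begin{prop}
\label{height}
Assume that $p$ is large and $d\leq p^{1-2/k}$. Then
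$$p^{3-2/k}\leq36\,\delta^{-2}d^2h_0(j).$$
\end{prop}

\begin{proof}
Take $\ell$ as in Lemma \ref{move}, and put
$$\kappa:=\left\lfloor\frac{\delta p}{9Ld}\right\rfloor,\qquad
T:=\frac{2d\,h_0(j)}{\delta p^2}.$$
Since $Ld\leq p^{1-1/k}$ and $p$ is large, we have $\kappa\geq\delta p/(18Ld)$
and $\kappa\geq2\delta^{-1}\log p$.
So Theorem \ref{cong} has at most $2\delta p$ exceptions.
By Lemma \ref{basic} (1), we have $\log N_c>T$ for at most $\delta p/2$ elements
$c$, and likewise for $\log N_{\ell c}$.

Hence one of the elements $c$ in Lemma \ref{move} avoids all three exceptional
sets. For this $c$, the numbers $N_c^{\ell-1}$ and $N_{\ell c}^{\ell-1}$ are
distinct positive integers, they are at most $e^{LT}$, and they are congruent
modulo $\ell^{\kappa}$. So $\ell^{\kappa}\leq e^{LT}$, and in particular
$\kappa\leq LT$. This gives
$$\frac{\delta p}{18Ld}\leq\frac{2Ld\,h_0(j)}{\delta p^2}.$$
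Since $L^2\leq p^{2/k}$, the assertion follows.
\end{proof}

\noindent
(Proof of Theorem \ref{main})

Choose $k\geq3$ with $(1-2/k)^{-1}\leq1+\varepsilon$. By enlarging
$C(\varepsilon)$, we may assume that $p$ is large.
Either $p^{1-2/k}<d$, or Proposition \ref{height} applies. In both cases
$$p^{1-2/k}\ll_kd+\bigl(d^2h_0(j)\bigr)^{1/3}$$
with an effective constant, and the theorem follows.
\qed

\begin{rmk}
The denominator of $j$ divides the minimal discriminant $\mathfrak{D}$ of $E/K$.
So Proposition \ref{height} also shows that
$\log\Norm_{K/\Q}(\mathfrak{D})\gg_{\varepsilon}p^{3-\varepsilon}/d$ whenever
$p\geq d^{1+\varepsilon}$ and $p$ is large in terms of $\varepsilon$.
\end{rmk}

\begin{thebibliography}{DKSS}

\bibitem{BG} \textit{L.\ Borisov, P.\ Gunnells},
Toric modular forms and nonvanishing of $L$-functions,
J. Reine Angew. Math. {\bf 539} (2001), 149--165.

\bibitem{CO} \textit{L.\ Carlitz, F.\ Olson},
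Maillet's determinant,
Proc. Amer. Math. Soc. {\bf 6} (1955), 265--269.

\bibitem{CP} \textit{P.\ Clark, P.\ Pollack},
The truth about torsion in the CM case,
C. R. Math. Acad. Sci. Paris {\bf 353} (2015), 683--688.

\bibitem{Co} \textit{R.\ Coleman},
Torsion points on curves and $p$-adic abelian integrals,
Ann. of Math. (2) {\bf 121} (1985), 111--168.

\bibitem{Da} \textit{S.\ David},
Points de petite hauteur sur les courbes elliptiques,
J. Number Theory {\bf 64} (1997), 104--129.

\bibitem{DR} \textit{P.\ Deligne, M.\ Rapoport},
Les sch\'emas de modules de courbes elliptiques,
Lecture Notes in Math. {\bf 349}, Springer, 1973, 143--316.

\bibitem{DKSS} \textit{M.\ Derickx, S.\ Kamienny, W.\ Stein, M.\ Stoll},
Torsion points on elliptic curves over number fields of small degree,
Algebra Number Theory {\bf 17} (2023), 267--308; arXiv:1707.00364.

\bibitem{DI} \textit{F.\ Diamond, J.\ Im},
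Modular forms and modular curves,
CMS Conf. Proc. {\bf 17}, Amer. Math. Soc., 1995, 39--133.

\bibitem{Dw} \textit{B.\ Dwork},
On the rationality of the zeta function of an algebraic variety,
Amer. J. Math. {\bf 82} (1960), 631--648.

\bibitem{HS1} \textit{M.\ Hindry, J.\ Silverman},
The canonical height and integral points on elliptic curves,
Invent. Math. {\bf 93} (1988), 419--450.

\bibitem{HS2} \textit{M.\ Hindry, J.\ Silverman},
Sur le nombre de points de torsion rationnels sur une courbe elliptique,
C. R. Acad. Sci. Paris S\'er. I Math. {\bf 329} (1999), 97--100.

\bibitem{Kam} \textit{S.\ Kamienny},
Torsion points on elliptic curves and $q$-coefficients of modular forms,
Invent. Math. {\bf 109} (1992), 221--229.

\bibitem{Kato} \textit{K.\ Kato},
$p$-adic Hodge theory and values of zeta functions of modular forms,
Ast\'erisque {\bf 295} (2004), 117--290.

\bibitem{Katz} \textit{N.\ Katz},
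$p$-adic properties of modular schemes and modular forms,
Lecture Notes in Math. {\bf 350}, Springer, 1973, 69--190.

\bibitem{La} \textit{S.\ Lang},
Introduction to Arakelov theory, Springer, 1988.

\bibitem{Mas} \textit{D.\ Masser},
Counting points of small height on elliptic curves,
Bull. Soc. Math. France {\bf 117} (1989), 247--265.

\bibitem{Maz} \textit{B.\ Mazur},
Modular curves and the Eisenstein ideal,
Publ. Math. IH\'ES {\bf 47} (1977), 33--186.

\bibitem{Me} \textit{L.\ Merel},
Bornes pour la torsion des courbes elliptiques sur les corps de nombres,
Invent. Math. {\bf 124} (1996), 437--449.

\bibitem{Pe} \textit{C.\ Petsche},
Small rational points on elliptic curves over number fields,
New York J. Math. {\bf 12} (2006), 257--268.

\bibitem{Sh} \textit{G.\ Shimura},
On the periods of modular forms,
Math. Ann. {\bf 229} (1977), 211--221.

\bibitem{Si} \textit{J.\ Silverman},
Advanced topics in the arithmetic of elliptic curves,
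Graduate Texts in Mathematics {\bf 151}, Springer, 1994.

\end{thebibliography}
\end{document}
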